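\documentclass[11pt,leqno]{article}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hu}{Hull}
\DeclareMathOperator{\dis}{dist}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Ad}{Ad}

\title{Free convex cocompact Kleinian groups of Hausdorff dimension at most one deform to classical Schottky groups}
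\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a free convex cocompact subgroup of $\Isom(\HH^N)$ whose limit set has Hausdorff dimension at most one can be deformed to a classical Schottky group, along a path on which all closed geodesics lengthen exponentially. There is no restriction on $N$ or on the rank. In particular, every finitely generated, non-elementary, purely loxodromic Kleinian group of critical exponent less than one is quasiconformally conjugate to a classical Schottky group. The constant one is optimal. For every $\varepsilon>0$, a single free group is the fundamental group of infinitely many pairwise non-homeomorphic convex cocompact hyperbolic $4$-manifolds whose limit sets are wild Cantor sets of dimension less than $1+\varepsilon$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Main Theorem}

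Let $N\ge3$ and $d=N-1$. A Kleinian group is a discrete subgroup $\G$ of $\Isom(\HH^N)$. Its orbits accumulate on the limit set $\Lambda_\G\subset\Sp^d$, whose complement $\Omega_\G$ is the region of discontinuity. We write $\fD_\G$ for the Hausdorff dimension of $\Lambda_\G$ and $\delta_\G$ for the critical exponent. The group is a \emph{classical Schottky group} if it has generators $g_1,\dots,g_r$ for which there are $2r$ pairwise disjoint closed round balls $B_i^\pm\subset\Sp^d$ with
\begin{equation}\label{pairing}
g_i(\Sp^d\setminus\inte B_i^-)=B_i^+\qquad(1\le i\le r).
\end{equation}
Such a group is free and convex cocompact.

A free convex cocompact subgroup of $\mathrm{PSL}(2,\mathbb C)$ need not be classical \cite{Marden}, but by Maskit's theorem \cite{Maskit} it is always quasiconformally conjugate to a classical group. In higher dimensions even the topological picture changes. Bestvina and Cooper \cite{BC} constructed a free Kleinian group in $\Isom(\HH^4)$ whose limit set is a wild Cantor set. Further examples, including ones without parabolic elements, are due to Matsumoto \cite{Matsumoto} and Gusevskii; see \cite[Section 7]{KapSurvey}.

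Small Hausdorff dimension should exclude such behavior. Kapovich asked whether every finitely generated Kleinian group with $\delta_\G<1$ is of classical Schottky type (\cite[Conjecture 10.14]{KapSurvey}, \cite[Problem 1.6]{KapGAFA}). For $\mathrm{PSL}(2,\mathbb C)$ this question is the subject of Hou's papers \cite{Hou10,Hou20,Hou23}, which are not used here. In arbitrary dimension, Liu and Wang \cite{LW} and Hou \cite{Hou26a} proved that a finitely generated torsion-free Kleinian group with $\delta_\G<1$ is free and geometrically finite. Hou \cite{Hou26b} then proved that a non-elementary torsion-free Kleinian group with $r$ generators is classical if
\[
\fD_\G\le\frac1{2000(3r-3)[203(6r-1)]^{3r-3}},
\]
or if $r=2$ and $\fD_\G\le1/3$. This bound is independent of $N$, but tends to zero with the rank.

We determine the optimal bound, independent of both dimension and rank, under which a free convex cocompact group is a deformation of a classical one. Our main results are the following two theorems.

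\begin{thm}\label{main}
Let $\G<\Isom(\HH^N)$ be non-elementary, torsion-free and convex cocompact. Suppose that
\[
\fD_\G\le1
\]
and that $\Lambda_\G$ is not a round circle. Then $\G$ is free, and the inclusion is the initial point of a continuous path $(\rho_t)_{t\ge0}$ of faithful convex cocompact representations of $\G$ in $\Isom(\HH^N)$ with the following properties.
\begin{itemize}
\item[(i)] The translation lengths satisfy $\ell(\rho_t(\g))\ge e^{t-s}\ell(\rho_s(\g))$ for all $\g\in\G$ and $s\le t$. Consequently $\fD_{\rho_t(\G)}\le e^{-t}\fD_\G$.
\item[(ii)] For all large $t$, the group $\rho_t(\G)$ is a classical Schottky group.
\end{itemize}
\end{thm}

\begin{thm}\label{sharp}
For every $\varepsilon>0$ there are an integer $r$ and convex cocompact groups $\G_1,\G_2,\ldots<\Isom^+(\HH^4)$, all free of rank $r$, with the following properties.
\begin{itemize}
\item[(i)] $\fD_{\G_n}<1+\varepsilon$ for all $n$.
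\item[(ii)] The region $\Omega_{\G_n}$ is aspherical and not simply connected. Hence $\Lambda_{\G_n}$ is a wild Cantor set, and no homeomorphism of $\Sp^3$ conjugates $\G_n$ to a classical Schottky group.
\item[(iii)] The manifolds $\HH^4/\G_n$ are pairwise non-homeomorphic.
\end{itemize}
\end{thm}

As recalled above, wild limit sets were known. The new assertions in Theorem \ref{sharp} are the dimension bound and the infinitude of topological types in a fixed rank. The two theorems have the following consequences.

\begin{cor}\label{qc}
Let $\G$ be as in Theorem \ref{main}. Then $\G$ is quasiconformally conjugate to a classical Schottky group, and $\HH^N/\G$ is diffeomorphic to the interior of a ball with $1$-handles attached. This applies to every finitely generated, non-elementary, purely loxodromic Kleinian group with $\delta_\G<1$.
\end{cor}
\begin{proof}
The first assertion follows from Theorem \ref{main} and the stability theorem, recalled as (B) in Section \ref{prelim}. A group as in the second assertion is geometrically finite by \cite{LW,Hou26a}. Having no parabolic elements, it is convex cocompact, and $\fD_\G=\delta_\G<1$.
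\end{proof}

Thus, for groups without parabolic elements, Kapovich's question has a positive answer up to quasiconformal conjugacy in every dimension. We do not claim that $\G$ itself is classical, and we do not treat groups with parabolic elements.

\begin{cor}\label{connected}
Let $F_r$ be the free group of rank $r\ge2$, and let $\mathcal S(N,r,s)$ be the space of faithful convex cocompact representations $F_r\to\Isom^+(\HH^N)$ with limit set of Hausdorff dimension at most $s$. If $0<s\le1$, then $\mathcal S(N,r,s)$ is path connected. If $s>1$, then for some $r$ the space $\mathcal S(4,r,s)$ has infinitely many components, even modulo $\operatorname{Aut}(F_r)$.
\end{cor}

For a convex cocompact $\G<\Isom(\HH^5)$, the conformally flat $4$-manifold $\Omega_\G/\G$ has a conformal metric of positive scalar curvature exactly when $\fD_\G<1$ \cite{Nayatani}. So Corollary \ref{connected} also says that these Kleinian structures of positive scalar curvature on $\#_r(\Sp^1\times\Sp^3)$ can all be deformed into one another, up to diffeomorphism, through structures of the same kind.

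\subsection{Strategy of the proof}

There are four steps. The first three prove Theorem \ref{main}, and the last proves Theorem \ref{sharp}.

{\bf Step one:} If $\G$ is free and $\fD_\G\le1$, any two limit points are separated by a round sphere that misses the limit set. At dimension exactly one this uses the Besicovitch--Federer projection theorem.

{\bf Step two:} Pulling $\HH^N$ apart along the translates of such a sphere gives an infinitesimal deformation that shortens no closed geodesic. For disjoint arcs on a surface this is Thurston's strip deformation \cite{Thurston}, studied infinitesimally by Danciger, Gu\'eritaud and Kassel \cite{DGK}. Our hyperplanes may cross one another, so a strip of positive width cannot be inserted. The first-order deformation is still defined.

{\bf Step three:} The main difficulty is that a path following these directions could leave every compact set in finite time, while some geodesics remain short. We exclude this by showing that separating spheres can be found with uniform clearance for all representations whose lengths dominate those of the initial one. The tool is a shortest carrier graph \cite{White}. The division of its edges into short and long ones follows Souto \cite{Souto} and Hou \cite{Hou26b}.

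{\bf Step four:} We cover a graph with two linked loops by a necklace of balls, as Gromov, Lawson and Thurston \cite{GLT} did for knots. Following the idea of Bestvina and Cooper \cite{BC}, we pair a ball on each loop with a ball on the arc joining the loops. We add two ingredients. The balls have two very different sizes, so that the graph looks like a cone from each of them; this forces the dimension close to one. Also, a loxodromic similarity arranges copies of the graph into $q$ linked chains. The integer $q$ changes the topology of the quotient without changing the group.

\subsection{Organization of the paper}

Section \ref{prelim} collects the quoted results and carries out Step one. Sections \ref{walls} and \ref{carriers} contain the estimates for Steps two and three. Theorem \ref{main} and Corollary \ref{connected} are proved in Section \ref{deform}. The groups of Theorem \ref{sharp} are constructed in Section \ref{necklace}, and their topology and dimension are studied in Sections \ref{topology} and \ref{dimension}.

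\subsection{Notations}

\begin{itemize}
\item $G=\Isom(\HH^N)$, and $F$ is a free group with basis $a_1,\dots,a_r$, where $r\ge2$. Thus $\Hom(F,G)=G^r$ is a smooth manifold.
\item $\cC\subset\Hom(F,G)$ is the set of faithful representations with convex cocompact image. Equivalently, their orbit maps are quasi-isometric embeddings. For $\rho\in\cC$, the limit set $\Lambda_\rho$ is a Cantor set, $\fD_\rho$ is its dimension, and $\Hu(\Lambda_\rho)$ is its convex hull.
\item $\ell_\g(\rho)$ is the translation length of $\rho(\g)$, and $\sys(\rho)=\inf_{\g\ne1}\ell_\g(\rho)$. We write $\ell(\rho)\ge\lambda\ell(\rho')$ if $\ell_\g(\rho)\ge\lambda\ell_\g(\rho')$ for all $\g\in F$.
\item $\angle_x$ is the metric on $\Sp^d$ given by angles at $x\in\HH^N$. The endpoints of the geodesic tangent to a unit vector $v$ are $v^\pm$, and $U_\rho$ is the set of $v$ with $v^\pm\in\Lambda_\rho$. The action of $\rho(F)$ on $U_\rho$ is cocompact.
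\item $\cH^s$ is Hausdorff measure. The letter $C$ denotes a positive constant that may change from line to line.
\end{itemize}

\section{Preliminary Estimates and Round Spheres}\label{prelim}

Besides standard facts on quasi-geodesics \cite{CDP}, we use the following three results.
\begin{itemize}
\item[(A)] If $\G$ is non-elementary and convex cocompact, then $\fD_\G=\delta_\G$ and $\cH^{\delta_\G}(\Lambda_\G)<\infty$ \cite{Su79}.
\item[(B)] The set $\cC$ is open. Representations in one component of $\cC$ are conjugate by a quasiconformal homeomorphism of $\Sp^d$, and their quotient manifolds are diffeomorphic \cite{Su85,Izeki,KapSurvey}.
\item[(C)] If $\rho,\rho'\in\cC$ and $\ell(\rho')\le\lambda\ell(\rho)$ with $\lambda\ge1$, then for each $\kappa>\lambda$ there is a $\kappa$-Lipschitz map $\phi:\HH^N\to\HH^N$ with $\phi\circ\rho(\g)=\rho'(\g)\circ\phi$ for all $\g$ \cite[Corollary 1.12]{GK}.
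\end{itemize}

\begin{lem}\label{dominate}
Let $\rho_0\in\cC$, $\rho\in\Hom(F,G)$ and $\lambda>0$. If $\ell(\rho)\ge\lambda\ell(\rho_0)$, then $\rho\in\cC$ and $\fD_\rho\le\fD_{\rho_0}/\lambda$.
\end{lem}
\begin{proof}
Fix $o\in\HH^N$. Given a reduced word $\g$, choose a letter $a\in\{a_i^{\pm1}\}$ such that $\g a$ is cyclically reduced. The axis of $\g a$ in the Cayley tree contains the identity, so the axis of $\rho_0(\g a)$ passes within a uniform distance of $o$. Hence, with constants independent of $\g$,
\[
\dis(o,\rho(\g)o)\ge\ell_{\g a}(\rho)-C\ge\lambda\ell_{\g a}(\rho_0)-C\ge\lambda\dis(o,\rho_0(\g)o)-C'.
\]
So $\rho\in\cC$. The dimension bound follows from (A) by comparing Poincar\'e series.
\end{proof}

\begin{lem}\label{equi}
The functions $\log\ell_\g$, $\g\ne1$, are smooth on $\cC$. Their first and second derivatives are locally bounded, uniformly in $\g$.
\end{lem}
\begin{proof}
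Regard $G$ as a subgroup of the complex orthogonal group $O(N+1,\mathbb C)$ of the Lorentz form. Each $\rho\in\cC$ is projective Anosov as a representation in $\mathrm{GL}(N+1,\mathbb C)$. This condition is open, and implies that the image of each $\g\ne1$ has a simple eigenvalue $\mu_\g$ of strictly largest modulus \cite{GW}. So all the $\mu_\g$ are holomorphic on one neighborhood of $\rho$ in $O(N+1,\mathbb C)^r$. Since determinants are $\pm1$, we have $|\mu_\g|>1$. Thus $\log|\mu_\g|$ is a positive pluriharmonic extension of $\ell_\g$. By Harnack's inequality and the interior estimates for harmonic functions, its derivatives of order at most two are bounded by $C\log|\mu_\g|$ on a smaller neighborhood, with $C$ independent of $\g$.
\end{proof}

We call $\rho\in\cC$ \emph{$\theta$-separated} if, for every $v\in U_\rho$ with base point $x$, there is a hyperplane $P$ such that
\begin{equation}\label{separated}
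\partial_\infty P\text{ separates }v^-\text{ from }v^+,\qquad \angle_x(\partial_\infty P,\Lambda_\rho)\ge\theta.
\end{equation}

\begin{lem}\label{spheres}
If $\rho\in\cC$ and $\fD_\rho\le1$, then $\rho$ is $\theta$-separated for some $\theta>0$.
\end{lem}
\begin{proof}
Use the upper half-space model with $\Lambda=\Lambda_\rho\subset\R^d$. By (A), $\cH^1(\Lambda)<\infty$. We claim that $\Lambda$ is purely unrectifiable. Otherwise some $C^1$ arc meets $\Lambda$ in a set of positive length. Let $\xi\in\Lambda$ be a density point of this set, and put $S_t(x)=(x-\xi)/t$. As $t\to0$, every point of some line through the origin is a limit of points of $S_t\Lambda$.

Let $o=(0,1)$. The points $S_t^{-1}o=(\xi,t)$ lie on a ray to $\xi$, so they are at bounded distance from points $\g_to$ with $\g_t\in\rho(F)$. Along a sequence $t\to0$ the isometries $S_t\g_t$ therefore converge to some $h\in G$. Then $S_t\Lambda=S_t\g_t\Lambda$ converges to $h\Lambda$. So the Cantor set $h\Lambda$ contains a line, which is absurd.

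By the Besicovitch--Federer theorem \cite[Theorem 18.1]{Mattila}, the orthogonal projection of $\Lambda$ to almost every line has length zero. Given two distinct limit points, choose such a line on which their images differ. Some point between the two images is not in the image of $\Lambda$. Its preimage, together with $\infty$, is a round sphere that separates the two points and misses $\Lambda$.

Thus each $v\in U_\rho$ satisfies (\ref{separated}) for some $P$ and some $\theta>0$. The same $P$ serves all nearby vectors with $\theta/2$. The lemma follows by cocompactness.
\end{proof}

\section{Walls and Lengthening Deformations}\label{walls}

In this section separating spheres are turned into tangent vectors to $\Hom(F,G)$. A \emph{marked hyperplane} is a pair $(P,w)$ with $w\in P$. Given a unit normal $\nu$ of $P$, let $X_{P,w}$ be the Killing field that translates at unit speed along the geodesic through $w$ in the direction $\nu$. In the hyperboloid model $X_{P,w}(y)=-\langle y,w\rangle\nu+\langle y,\nu\rangle w$, so
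\begin{equation}\label{killing}
X_{P,w}(y)=\cosh\dis(y,w)\,\nu\qquad(y\in P).
\end{equation}
The next lemma is the first variation formula for strip deformations; compare \cite{DGK}. The hyperplanes in it need not be disjoint or distinct.

\begin{lem}\label{variation}
Let $\rho\in\cC$. Let $(P_j,w_j)_{j\in J}$ be a $\rho$-equivariant family of marked hyperplanes with $\partial_\infty P_j\cap\Lambda_\rho=\emptyset$, where $F$ acts freely on $J$ with finitely many orbits. Then there is a tangent vector $u$ to $\Hom(F,G)$ at $\rho$ such that, for all $\g\ne1$,
\begin{equation}\label{formula}
d\ell_\g(u)=\sum_j\cosh\dis(y_j,w_j)\,\sin\vartheta_j.
\end{equation}
The sum is over the indices $j$, modulo $\langle\g\rangle$, for which $P_j$ crosses the axis of $\rho(\g)$. Here $y_j$ is the crossing point and $\vartheta_j\in(0,\pi/2]$ is the crossing angle.
\end{lem}
\begin{proof}
We suppress $\rho$ from the notation for the action. The closure of each $P_j$ is compact in $\HH^N\cup\Omega_{\rho(F)}$, where the action is properly discontinuous. So the family is locally finite. For points $x,y$ on none of the hyperplanes, let $\Phi(x,y)$ be the sum of the fields $X_{P_j,w_j}$ over those $P_j$ that separate $x$ from $y$, with normals pointing to the side of $y$. Then
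\[
\Phi(x,z)=\Phi(x,y)+\Phi(y,z),\qquad\Phi(\g x,\g y)=\Ad(\g)\Phi(x,y).
\]
Hence $\g\mapsto\Phi(o,\g o)$ is a cocycle. Let $u$ be the initial velocity of the path $\rho_t(a_i)=\exp(t\Phi(o,a_io))\rho(a_i)$. By the cocycle identity, $\frac{d}{dt}\big|_{0}\rho_t(\g)\rho(\g)^{-1}=\Phi(o,\g o)$ for every $\g$.

Changing $o$ changes the cocycle by a coboundary. This is an infinitesimal conjugation, which does not affect $d\ell_\g(u)$. So we may take $o$ on the axis $c$ of $\rho(\g)$. The smooth functions $\ell_\g(\rho_t)\le\dis(o,\rho_t(\g)o)$ agree at $t=0$, so they have the same derivative there. It is the inner product of $\Phi(o,\g o)$ with $\dot c$ at $\g o$. The inner product of a Killing field with $\dot c$ is constant along $c$. Evaluating each summand at its crossing point and using (\ref{killing}) gives (\ref{formula}).
\end{proof}

\begin{prop}\label{direction}
Given $\theta,\sigma>0$, there is $\beta=\beta(\theta,\sigma,N)$ with the following property. If $\rho\in\cC$ is $\theta$-separated and $\sys(\rho)\ge\sigma$, then some tangent vector $u$ at $\rho$ satisfies
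\[
2\le d\log\ell_\g(u)\le\beta\qquad\text{for all }\g\ne1.
\]
\end{prop}
\begin{proof}
All constants in this proof depend only on $\theta,\sigma,N$. Fix $x\in\HH^N$. Consider the triples $(P,\xi,\xi')$ such that $\partial_\infty P$ separates $\xi$ from $\xi'$ and has $\angle_x$-distance at least $\theta$ from both. They form a compact set. So there is $R\ge1$ such that the geodesic $(\xi,\xi')$ always crosses $P$ within distance $R$ of $x$, at an angle whose sine is at least $1/R$.

Give the unit tangent bundle the Sasaki metric. Choose $0<\eta<\sigma$ so that $\dis(v,v')<\eta$ implies $\angle_x(v^\pm,v'^\pm)<\theta$, where $x$ is the base point of $v$. Let $J\subset U_\rho$ be maximal among the invariant subsets whose points are at mutual distance at least $\eta$. Each single orbit has this property, so every vector of $U_\rho$ is at distance less than $\eta$ from $J$. By cocompactness $J$ consists of finitely many orbits. For $v\in J$ choose, equivariantly, a hyperplane $P_v$ as in (\ref{separated}), and mark it at the point $w_v$ where the geodesic of $v$ crosses it. Let $u$ be given by Lemma \ref{variation}.

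If an axis crosses $P_v$, it does so within $R$ of the base point of $v$, hence within $2R$ of $w_v$. So every term of (\ref{formula}) lies between $1/R$ and $\cosh2R$. It also follows that a unit segment of an axis crosses at most $C$ of the $P_v$, because the corresponding vectors are $\eta$-separated and based in a ball of radius $R+1$.

Conversely, every segment of an axis of length $2R+2\eta$ crosses some $P_v$. Indeed, the tangent vector at its midpoint is within $\eta$ of some $v\in J$. Then $\partial_\infty P_v$ separates the endpoints of the axis, and the crossing point is within $R+\eta$ of the midpoint.

Applying these bounds to $\g^n$ and letting $n\to\infty$, we get $\ell_\g/C\le d\ell_\g(u)\le C\ell_\g$. Now replace $u$ by $2Cu$.
\end{proof}

\section{Carrier Graphs and Uniform Separation}\label{carriers}

Throughout this section we fix $\rho_*\in\cC$ and put
\[
\cR=\{\rho\in\Hom(F,G):\ell(\rho)\ge\ell(\rho_*)\}.
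\]
This set is closed, and $\cR\subset\cC$ by Lemma \ref{dominate}. It is not compact modulo conjugation. Constants may depend on $\rho_*$, but not on $\rho\in\cR$. By (C) and nearest point projection, for every $\rho\in\cR$ and $\kappa>1$ there is a $(\rho,\rho_*)$-equivariant $\kappa$-Lipschitz map
\begin{equation}\label{phi}
\phi_\rho:\HH^N\to\Hu(\Lambda_{\rho_*}).
\end{equation}

A \emph{carrier} for $\rho$ is a $\rho$-equivariant map $f:T\to\HH^N$, geodesic on edges, where $T$ is a simplicial tree on which $F$ acts freely and cocompactly. Its length is the sum of the lengths of the images of the edges, one from each orbit. There is a carrier of least length in which no edge is mapped to a point and every vertex has valence at least three (\cite{White}, \cite[Lemma 5.6]{Hou26b}). We call it \emph{minimal}. Then $T/F$ has at most $2r-2$ vertices and $3r-3$ edges. We give $T$ the path metric $d_T$ for which $f$ is isometric on edges, and abbreviate $\dis(f(x),f(y))$ to $\dis(x,y)$.

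Minimality is used in one way. Let $[p,z]$ be a segment in an edge of $T$. Suppose that $p'\in T$ is joined to $p$ by a path that avoids the interiors of all translates of $[p,z]$. After subdividing, we can slide the end $p$ of $[p,z]$ along this path, equivariantly, and straighten the new edge. This is a homotopy equivalence of the quotient graph, so it gives another carrier. Therefore
\begin{equation}\label{slide}
\dis(p',z)\ge\dis(p,z).
\end{equation}

\begin{prop}\label{tree}
There is a constant $C$ such that every minimal carrier of every $\rho\in\cR$ satisfies
\[
\dis(x,y)\ge d_T(x,y)/C-C\qquad(x,y\in T).
\]
\end{prop}
\begin{proof}
It suffices to show that any sequence of minimal carriers $f_n:T_n\to\HH^N$ for representations $\rho_n\in\cR$ has a subsequence along which one constant works. After passing to a subsequence, $T_n/F$ is a fixed graph, and the length of each edge either stays bounded or tends to infinity. Call the edges short and long accordingly. A \emph{cluster} is a component of the union of the vertices and short edges of $T_n$. The constants below are independent of $n$.

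{\bf Step 1:} \emph{Clusters are uniformly quasi-isometrically embedded.} There are boundedly many orbits of clusters, so we may treat them one at a time. Let $S$ be a cluster, $H<F$ its stabilizer, and $x\in S$ a vertex. If $H$ is trivial, $S$ has bounded diameter. Otherwise a spanning tree of $S/H$ gives a basis of $H$ whose elements move $x$ a bounded distance in $T_n$.

Take $\kappa=2$ in (\ref{phi}). After translating $S$ and $x$ by an element of $F$, the point $y=\phi_{\rho_n}(f_n(x))$ lies in a fixed compact set. Under $\rho_*$, the basis elements move $y$ a bounded distance, so they belong to a fixed finite subset of $F$. After passing to a subsequence, $H$ and its basis do not depend on $n$. Finitely generated subgroups of $F$ are undistorted. So for $h\in H$, with word length $|h|$ in this basis,
\[
2\dis(x,hx)\ge\dis(y,\rho_*(h)y)\ge|h|/C-C\ge d_{T_n}(x,hx)/C'-C.
\]
Every point of $S$ is at bounded distance from $Hx$, so Step 1 follows. In particular, $f_n(S)$ is uniformly quasiconvex, and the axes of the nontrivial elements of $H$ lie in a uniform neighborhood of it. If there are no long edges, the proof is complete.

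{\bf Step 2:} \emph{The union $S^+$ of a cluster $S$ with the long edges that meet it is uniformly quasi-isometrically embedded.} Let $e,e'$ be distinct long edges leaving $S$ at $p,p'$, and let $z\in e$ and $z'\in e'$. By (\ref{slide}), $f_n(p)$ is a nearest point of $f_n(S)$ to $f_n(z)$, and similarly for $p'$ and $z'$. The standard properties of projection to a quasiconvex set give a constant $C_1$ such that
\[
\dis(z,y)\ge\dis(z,p)+\dis(p,y)-C_1\qquad(y\in S),
\]
and such that, when $\dis(p,p')\ge C_1$,
\begin{equation}\label{through}
\dis(z,z')\ge\dis(z,p)+\dis(p,p')+\dis(p',z')-C.
\end{equation}
In view of Step 1, it remains to prove (\ref{through}) when $\dis(p,p')<C_1$.

Fix a large number $t$, and take $n$ so large that all long edges are longer than $2t$. Let $z_t\in e$ and $z'_t\in e'$ be at distance $t$ from $p$ and $p'$. We claim that
\begin{equation}\label{diverge}
\dis(z_t,z'_t)\ge t.
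\end{equation}
Orient $e$ and $e'$ away from $S$. If they lie in different orbits of oriented edges, then the path from $p'$ through $S$ to $p$ and on to $z_t$ avoids the interiors of the translates of $[p',z'_t]$. So (\ref{slide}) gives (\ref{diverge}). Otherwise $z'_t=hz_t$ for some $h\in H\setminus\{1\}$. The distance $D$ from $f_n(z_t)$ to the axis of $\rho_n(h)$ is at least $t-C$, and
\[
\sinh\tfrac12\dis(z_t,hz_t)\ge\cosh D\,\sinh\tfrac12\ell_h(\rho_n)\ge\cosh D\,\sinh\tfrac12\sys(\rho_*).
\]
Hence $\dis(z_t,z'_t)\ge2t-C\ge t$, since $t$ is large. This proves (\ref{diverge}).

If the Gromov product of $f_n(z)$ and $f_n(z')$ at $f_n(p)$ exceeded $t+C_1$, thinness of triangles would bound $\dis(z_t,z'_t)$ in terms of $C_1$ alone. For large $t$ this contradicts (\ref{diverge}). So the Gromov product is at most $t+C_1$, which gives (\ref{through}).

{\bf Step 3:} A segment of $T_n$ that is shorter than every long edge lies in some $S^+$. Thus $f_n$ maps geodesics to local quasi-geodesics with fixed constants, on a scale that tends to infinity. The local-to-global principle \cite[Chapter 3]{CDP} completes the proof.
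\end{proof}

\begin{prop}\label{uniform}
If $\fD_{\rho_*}<1$, there is $\theta>0$ such that every $\rho\in\cR$ is $\theta$-separated.
\end{prop}
\begin{proof}
Choose $\kappa>1$ and $s<1$ with $\kappa\fD_{\rho_*}<s$. By (A) and cocompactness, for all $y,y'\in\Hu(\Lambda_{\rho_*})$ at most $Ce^{sR}$ elements $\g$ satisfy $\dis(y,\rho_*(\g)y')\le\kappa R$.

Let $f:T\to\HH^N$ be a minimal carrier of $\rho\in\cR$, and let $v\in U_\rho$ have base point $x$. Applying (\ref{phi}) to each of the at most $2r-2$ orbits of vertices, we see that at most $Ce^{sR}$ vertices are mapped into the ball $B(x,R)$. The same bound, with a larger $C$, holds for the number of edges whose images meet $B(x,R)$. Indeed, if there are two or more such edges, then by Proposition \ref{tree} and the Morse lemma the paths joining them are mapped into $B(x,R+C)$. So each of these edges has an endpoint mapped into that ball, and valences are at most $6r$.

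Again by the Morse lemma, every ray from $x$ to a point of $\Lambda_\rho$ stays within a uniform distance $C_2$ of $f(T)$. So its point on the sphere $\partial B(x,R)$ is within $C_2$ of one of at most $Ce^{sR}$ geodesic segments. If a geodesic $c$ is closest to $x$ at $c(0)$, then $\dis(x,c(t))=\dis(x,c(0))+|t|+O(1)$. Hence the points of $\partial B(x,R)$ within $C_2$ of one segment form at most two sets of bounded diameter. It follows that $\Lambda_\rho$ is covered by at most $Ce^{sR}$ sets of $\angle_x$-diameter at most $Ce^{-R}$.

Consider the image of $\Lambda_\rho$ under the $1$-Lipschitz map $\angle_x(v^+,\cdot):\Sp^d\to[0,\pi]$. Its $e^{-R}$-neighborhood has length at most $Ce^{(s-1)R}$. Fix $R$, independently of $\rho$ and $v$, so that this is less than $\pi$, and choose $\varphi\in(0,\pi)$ outside the neighborhood. The round sphere $\{\angle_x(v^+,\cdot)=\varphi\}$ satisfies (\ref{separated}) with $\theta=e^{-R}$.
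\end{proof}

The last result of this section also follows from \cite[Theorem 5.8]{Hou26b}. With Proposition \ref{tree} available, the midpoint hyperplanes used there give a short proof.

\begin{lem}\label{classical}
There is $L$ such that $\rho(F)$ is classical for every $\rho\in\cR$ with $\sys(\rho)>(3r-3)L$.
\end{lem}
\begin{proof}
Take a minimal carrier. The edges of $T/F$ of length at most $L$ contain no circuit, so they lie in a spanning tree. Lift this tree to $S\subset T$. Exactly $2r$ edges leave $S$. They are longer than $L$, and they are paired, with reversal of their outward orientations, by a basis of $F$. For each of them take the half-space beyond the perpendicular bisector of its image. The ideal balls of these half-spaces satisfy (\ref{pairing}).

Let $m,m'$ be the images of the midpoints of two such edges, and $p,p'$ the images of their endpoints in $S$. By Proposition \ref{tree}, the segment $[m,m']$ passes within a uniform distance of $p$ and $p'$. So as $L\to\infty$ its length tends to infinity, and its angles with $[m,p]$ and $[m',p']$ tend to zero, uniformly. Seen from the midpoint of $[m,m']$, the two ideal balls then shrink to antipodal points. For large $L$ they are disjoint.
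\end{proof}

\section{Deformation to Classical Groups}\label{deform}

\begin{proof}[Proof of Theorem \ref{main}]
The topological dimension of $\Lambda_\G$ is at most $\fD_\G\le1$. If it equals one, the two dimensions agree, and then $\Lambda_\G$ is a round circle \cite{BK,KapGAFA}. So $\Lambda_\G$ is totally disconnected. A torsion-free hyperbolic group with totally disconnected boundary is free, by Stallings' theorem. Thus the inclusion of $\G$ is a point of $\cC$, for some $r\ge2$.

Call a piecewise smooth path in $\cC$ \emph{$\beta$-admissible} if
\[
1\le\frac d{dt}\log\ell_\g(\rho_t)\le\beta+1\qquad\text{for all }\g\ne1.
\]
Suppose that a vector $u$ at $\rho$ satisfies the conclusion of Proposition \ref{direction}. Extend it to a smooth vector field. By Lemma \ref{equi}, the integral curves of this field are $\beta$-admissible near $\rho$. So there is $\tau>0$ such that a $\beta$-admissible path of duration $\tau$ starts at each point of some neighborhood of $\rho$.

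By Lemma \ref{spheres} and Proposition \ref{direction}, this applies to the inclusion of $\G$, for some value of $\beta$. Follow the resulting path for a positive time, and call its endpoint $\rho_*$. By Lemma \ref{dominate}, $\fD_{\rho_*}<1$. Define $\cR$ from $\rho_*$ as in Section \ref{carriers}. By Propositions \ref{uniform} and \ref{direction}, a single value of $\beta$ now serves at every point of $\cR$.

For $\lambda\ge1$, let $\cR_\lambda=\{\rho\in\cR:\ell(\rho)\le\lambda\ell(\rho_*)\}$. This set is closed. By (C), each of its points has a conjugate $\rho$ with
\[
\dis(o,\rho(a_i)o)\le2\lambda\dis(o,\rho_*(a_i)o)\qquad(1\le i\le r).
\]
So $\cR_\lambda$ is compact modulo conjugation. Hence there is $\tau_\lambda>0$ such that a $\beta$-admissible path of duration $\tau_\lambda$ starts at every point of $\cR_\lambda$.

A $\beta$-admissible path from $\rho_*$ of duration at most $n$ ends in $\cR_\lambda$ with $\lambda=e^{(\beta+1)n}$. So it can be prolonged to duration $n$ in finitely many steps. Doing this for $n=1,2,\dots$ gives a path defined for all time. Together with the initial piece, it satisfies (i), by integration and Lemma \ref{dominate}. It stays in $\cR$ after the initial piece, and its systole tends to infinity. So Lemma \ref{classical} gives (ii).
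\end{proof}

\begin{proof}[Proof of Corollary \ref{connected}]
The assertion for $s>1$ follows from (B) and Theorem \ref{sharp}, which is proved below. Let $s\le1$ and $\mathcal S=\mathcal S(N,r,s)$. By Theorem \ref{main}, it suffices to join the classical points of $\mathcal S$ to each other.

Fix a basis of $F$. A \emph{configuration} consists of half-spaces $E_i^\pm$ with disjoint closed ideal balls, points $w_i^\pm\in\partial E_i^\pm$, and orientation preserving isometries $g_i$ that satisfy (\ref{pairing}) and $g_iw_i^-=w_i^+$. Configurations form a path connected space: the balls can be shrunk and moved freely in $\Sp^d$, since $d\ge2$, and the choices for each $g_i$ form a copy of $SO(d)$.

Let $X_i^\pm$ be the Killing field of $(\partial E_i^\pm,w_i^\pm)$ that points into $E_i^\pm$. We \emph{stretch} a configuration by $t$ by moving $(E_i^\pm,w_i^\pm)$ by $\exp(tX_i^\pm)$ and replacing $g_i$ by $\exp(2tX_i^+)g_i$. At each time, the velocity of this path is twice the vector of Lemma \ref{variation} for the translates of the marked hyperplanes. So lengths do not decrease, and the dimension does not increase. After stretching by $t$, the half-spaces are at least $2t$ apart, so the dimension is at most $\log(2r-1)/(2t)$ \cite[Proposition 2.8]{Hou26b}. Two configurations in $\mathcal S$ can therefore be joined in $\mathcal S$: stretch both by a large $t$, and follow the stretch of any path between them.

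It remains to change the basis. Permuting or inverting generators preserves classicality. So it is enough to find one point of $\mathcal S$ that is classical for both $(a_1,a_2,a_3,\dots)$ and $(a_1,a_2a_1^{-1},a_3,\dots)$. Let $g_1(x)=\lambda x$ on $\R^d$. Take $B_2^-$ near $|x|=1$, and take $B_2^+$ and all $B_i^\pm$ with $i\ge3$ near $|x|=\lambda^{1/2}$. The annulus $\lambda^{-1/4}<|x|<\lambda^{3/4}$ exhibits the first basis as classical. The annulus $\lambda^{1/4}<|x|<\lambda^{5/4}$, with $g_1B_2^-$ in place of $B_2^-$, does so for the second. For large $\lambda$ and small balls the dimension is at most $s$.
\end{proof}

\section{Necklace Groups}\label{necklace}

We now construct the groups of Theorem \ref{sharp}. Fix integers $M\ge10$ and $q\ge3$, and put $L=4M^2$. The integer $M$ will control the dimension, and $q$ the topology.

{\bf The graph.} Let $K_0\subset\R^3$ be the union of the two rectangular loops
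\[
E_1=\partial\bigl([0,3L]\times[-L,L]\times\{0\}\bigr),\qquad E_2=\partial\bigl([2L,5L]\times\{0\}\times[-L,L]\bigr)
\]
and the bridge $E_0=[2L,3L]\times\{0\}\times\{0\}$ that joins them. The loops have linking number $\pm1$. The graph $K_0$ has eleven straight edges and ten \emph{nodes}, namely eight corners and the two ends of $E_0$.

Place a \emph{large} closed ball of radius $\sqrt{M^2-1/2}$ at each node. Place a \emph{small} closed ball of radius $1/\sqrt2$ at each integer point of $K_0$ whose distance from every node is at least $M$. The interiors of these balls cover $K_0$. Two balls are \emph{adjacent} if their centers are consecutive on an edge. Each edge carries an odd number of small balls. So we can label the balls \emph{even} and \emph{odd} in such a way that large balls are even and adjacent balls have opposite labels.

{\bf The similarity.} For $A>0$ put $a=(-A,0,0)$ and $\mu=1+4L/A$. Let $\mathsf R$ be the linear rotation by $2\pi/q$ about the third coordinate axis, and define
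\[
g(x)=a+\mu^{1/q}\mathsf R(x-a),\qquad h(x)=g^q(x)=\mu x+(4L,0,0).
\]
Let $\mathcal V$ be the solid cone with apex $a$ and half-angle $\pi/(2q)$ whose axis points along the positive first coordinate direction. The cones $g^i\mathcal V$, $0\le i<q$, meet only at $a$. We fix $A$ so large that:
\begin{itemize}
\item[(a)] the balls of $K_0$ lie in $\mathcal V$, at distance at least $qL$ from $\partial\mathcal V$;
\item[(b)] $\dis(K_0,h^jK_0)\ge L/2$ for $j\ne0$, and the projections of $K_0$ and $h^jK_0$ to the first axis are disjoint for $|j|\ge2$;
\item[(c)] $E_2$ and $hE_1$ have linking number $\pm1$.
\end{itemize}
This is possible because $h$ converges to the translation by $(4L,0,0)$ as $A\to\infty$, and $h$ is monotone in the first coordinate.

Put $K=\bigcup_{j\in\Z}g^jK_0$. Let $\{B_v\}$ be the family of all images of the balls of $K_0$ under powers of $g$, with the induced labels and adjacency relation $\sim$. Let $c_v$ and $r_v$ be the center and radius of $B_v$, and let $P_v\subset\HH^4$ be the hyperplane bounded by $\partial B_v$. Set $\alpha=\operatorname{arcosh}(7/5)$.

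\begin{lem}\label{balls}
The family $\{B_v\}$ has the following properties.
\begin{itemize}
\item[(1)] Adjacent spheres are orthogonal. If $u\ne v$ are not adjacent, then $B_u\cap B_v=\emptyset$ and $\dis(P_u,P_v)\ge\alpha$.
\item[(2)] The intersection of $K$ with the open ball $B(c_v,Mr_v)$ is a union of radii of that ball.
\item[(3)] $\displaystyle\int_{K\setminus B(c_v,Mr_v)}|x-c_v|^{-2}\,d\cH^1(x)\le\frac{420}{Mr_v}$.
\end{itemize}
\end{lem}
\begin{proof}
For adjacent balls, $|c_u-c_v|^2=r_u^2+r_v^2$. Between non-adjacent balls of $K_0$ there is a Euclidean gap of at least $\frac25\min\{r_u,r_v\}$. The closest case is a large ball and the second small ball on an edge, where the gap exceeds $1-1/\sqrt2$. For balls in different copies of $K_0$, we may assume that the larger copy is $K_0$. Then the radii are at most $M$ and the centers are at least $2M^2$ apart, so the same bound holds. Now (1) follows from
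\[
\cosh\dis(P_u,P_v)=\frac{|c_u-c_v|^2-r_u^2-r_v^2}{2r_ur_v}\ge1+\frac{|c_u-c_v|-r_u-r_v}{\min\{r_u,r_v\}}.
\]

For (2) and (3) we may assume that $c_v\in K_0$. Assertion (2) holds because $Mr_v<M$ for a small ball and $Mr_v<L/4$ for a large one.

Let $\Sigma=\bigcup_jh^jK_0$. We claim that a ball of radius $t$ meets $\Sigma$ in length at most $105t$. The ball projects to an interval of length $2t$ on the first axis. Each copy $h^jK_0$ has length $21/5$ times that of its projection, and by (b) no point lies in three projections. So the copies projecting into the interval have total length at most $17t$. At most four other copies meet the ball, and each contributes at most $22t$. This proves the claim. Integration by parts now gives
\begin{equation}\label{tail}
\int_{\Sigma\setminus B(c,t)}|x-c|^{-2}\,d\cH^1(x)\le210/t
\end{equation}
for all $c$ and $t$, and the same holds for each $g^i\Sigma$. Apply this to $\Sigma$ with $t=Mr_v$. By (a), it applies to the other $q-1$ sets $g^i\Sigma$ with $t=qL\ge qMr_v$. Summing gives (3).
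\end{proof}

{\bf The pairings.} Choose four distinct small even balls of $K_0$, on edges parallel to the first axis: $p_1$ on $E_1$, $p_2$ on $E_2$, and $\bar p_1,\bar p_2$ on $E_0$, with $\bar p_1$ the one closer to $E_1$. Define an involution $v\mapsto\bar v$, commuting with $g$, that exchanges $p_i$ with $\bar p_i$ and fixes the other balls of $K_0$. Let $s_v$ be the translation taking $B_{\bar v}$ to $B_v$, followed by the inversion in $\partial B_v$. Then $s_{\bar v}=s_v^{-1}$, and $s_v$ maps the exterior of $B_{\bar v}$ onto $\inte B_v$. By orthogonality, $s_v$ maps the balls adjacent to $B_{\bar v}$ onto those adjacent to $B_v$. Therefore
\begin{equation}\label{relations}
s_vs_{\bar v}=1,\qquad s_vs_{u'}s_v^{-1}=s_u\quad\text{if $v$ is even, $u\sim v$ and $s_vB_{u'}=B_u$}.
\end{equation}

Let $W$ be the group generated by all the $s_v$, and let $\widehat\G=\langle W,g\rangle$. Let $\cP\subset\HH^4$ be the complement of the open half-spaces over the $B_v$, and put
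\[
D=\R^3\setminus\Bigl(\{a\}\cup\bigcup_v\inte B_v\Bigr).
\]
Fix $o\in\inte\cP$. A \emph{wall} is a $W$-translate of some $P_v$. For $w\in W$, let $|w|$ be the number of walls separating $o$ from $wo$.

\begin{lem}\label{tiling}
The polyhedron $\cP$ is a fundamental polyhedron for $W$, and (\ref{relations}) is a presentation of $W$. The interiors of the tiles $w\cP$ are the components of the complement of the walls. The group $\widehat\G=W\rtimes\langle g\rangle$ is convex cocompact, its region of discontinuity is $\Omega=\bigcup_{w\in W}wD$, and
\begin{equation}\label{wordlength}
|w|\le2+\frac2\alpha\dis(o,wg^jo)\qquad(w\in W,\ j\in\Z).
\end{equation}
\end{lem}
\begin{proof}
The maps $s_v$ pair the faces of the locally finite polyhedron $\cP$. No three faces meet, because the adjacency graph is bipartite. If $v$ is even and $u\sim v$, then the four right-angled tiles $\cP$, $s_u\cP$, $s_v\cP$ and $s_us_v\cP=s_vs_{u'}\cP$ fit together around $P_u\cap P_v$. This is the cycle condition of Poincar\'e's polyhedron theorem \cite[Section 13.5]{Ratcliffe}.

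Consider an open ball of radius $\alpha/2$ centered in $\cP$. By Lemma \ref{balls}(1), it meets none of the $P_v$, or one, or two adjacent ones. It misses every other bounding hyperplane of the one, two or four tiles assembled along these. Indeed, such a hyperplane either is another $P_v$ or is at distance at least $\alpha$ from one that meets the ball. So these tiles cover the ball. This gives the completeness hypothesis of Poincar\'e's theorem, and the first assertion follows.

The same local picture shows that the union of the boundaries of the tiles is a union of complete hyperplanes. It also shows that a segment shorter than $\alpha$ meets at most two walls. Since $g$ preserves $\cP$, this gives (\ref{wordlength}).

The map $g$ normalizes $W$, and the stabilizer of $\cP$ in $\widehat\G$ is $\langle g\rangle$. So $\widehat\G=W\rtimes\langle g\rangle$ is discrete. Each point of $D$ has a neighborhood in $\HH^4\cup\Sp^3$ covered by one, two or four translates of $\cP\cup D$. Hence $D\subset\Omega$. The quotient $(\cP\cup D)/\langle g\rangle$ is compact, so its image in $(\HH^4\cup\Omega)/\widehat\G$ is compact. This image is dense, so it is everything. Thus $\Omega=WD$, and $\widehat\G$ is convex cocompact \cite{Bowditch}.
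\end{proof}

\begin{prop}\label{free}
There is a finite index subgroup $\G_q<\widehat\G$ that contains $g$, preserves orientation, and is free of a rank depending only on $M$.
\end{prop}
\begin{proof}
Each relation in (\ref{relations}) involves a single copy of $K_0$. So $\widehat\G\cong W_0*\langle g\rangle$, where $W_0$ is presented by the generators and relations belonging to $K_0$. The group $W_0$ does not depend on $q$. We show that it is virtually free.

Removing $p_1,p_2,\bar p_1,\bar p_2$ from the adjacency graph of $K_0$ leaves three trees. The tree $T_0$ lies between $\bar p_1$ and $\bar p_2$, and for $i=1,2$ the tree $T_i$ contains the rest of $E_i$. Let $Q_i$ be the right-angled Coxeter group of $T_i$. It is the fundamental group of a finite tree of finite groups. For $i=1,2$, one neighbor of $\bar p_i$ gives a generator $x_i'\in Q_i$, and the other gives a generator $y_i'\in Q_0$. The corresponding neighbors of $p_i$ give generators $x_i,y_i$, both in $Q_i$. With $t_i=s_{p_i}$, the remaining relations are
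\[
t_ix_i't_i^{-1}=x_i,\qquad y_i'=t_i^{-1}y_it_i.
\]
The first defines an HNN extension $Q_i^*$ of $Q_i$ over $\Z_2$. The second identifies an involution of $Q_i^*$ with an involution of $Q_0$. Hence
\[
W_0=Q_1^**_{\Z_2}Q_0*_{\Z_2}Q_2^*.
\]
So $W_0$ is the fundamental group of a finite graph of finite groups, and is virtually free \cite{Serre}.

Choose an orientation preserving free normal subgroup $W_0'<W_0$ of finite index $k$. Let $\G_q$ be the kernel of the map $W_0*\langle g\rangle\to W_0/W_0'$ that kills $g$. It is the free product of $W_0'$ and $k$ conjugates of $\langle g\rangle$.
\end{proof}

\section{Topology of Necklace Groups}\label{topology}

In this section we study $\Omega$ and the closed orientable $3$-manifold $Y_q=\Omega/\G_q$. We use Whitehead's gluing lemma. Suppose that two aspherical complexes are glued along a connected aspherical subcomplex that is $\pi_1$-injective in both. Then the union is aspherical, and both pieces are $\pi_1$-injective in it.

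The rays from $a$ project to a Seifert fibration of $(\R^3\setminus\{a\})/\langle g\rangle$, whose base is a sphere with two cone points of order $q$. The image of $\mathcal V\setminus\{a\}$ is a fibered solid torus $V$. The closure $Z_q$ of its complement fibers over a disk with these two cone points. So $Z_q$ is aspherical with incompressible boundary, and $\pi_1(Z_q)$ is a central extension of $\Z_q*\Z_q$ by $\Z$.

The \emph{faces} of $D$ are the surfaces $D\cap\partial B_v$. They are annuli or pairs of pants, and the odd ones are annuli.

\begin{lem}\label{tile}
The manifold $D$ is connected and aspherical, its faces are $\pi_1$-injective, and $\pi_1(Z_q)$ injects into $\pi_1(D/\langle g\rangle)$.
\end{lem}
\begin{proof}
The union of the balls of $K_0$ is a regular neighborhood of $K_0$, so $D$ is connected. Let $H\subset\inte V$ be the image of this neighborhood, and put $V'=V\setminus\inte H$. Then $D/\langle g\rangle=Z_q\cup_{\partial V}V'$.

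A sphere in $V'$ bounds a ball in $V$. If this ball contained $H$, one of its lifts would contain $K_0$ and miss $hK_0$, contrary to (c). So $V'$ is irreducible, and it is aspherical by the sphere theorem. A compressing disk for $\partial V$ in $V'$ would be a meridian disk of $V$. A lift of it would cut off from $\mathcal V$ a ball that contains $h^jK_0$ and misses $h^{j+1}K_0$ for some $j$, again contrary to (c). So $\partial V$ is incompressible in $V'$. The gluing lemma gives the first and last assertions.

Suppose that a face is not $\pi_1$-injective. By the loop theorem, an essential simple loop in it bounds a disk in $D$. In an annulus or a pair of pants, such a loop is parallel to a boundary circle $\partial B_u\cap\partial B_v$. Adding the flat disk spanned by this circle, we get a sphere that meets $K$ transversely in exactly one point. This point cannot lie on a copy of $E_1$ or $E_2$, since a loop meets a sphere an even number of times. So it lies on a copy of $E_0$, and the sphere separates two linked loops. This is a contradiction.
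\end{proof}

\begin{prop}\label{wild}
The region $\Omega$ is aspherical, and $\pi_1(D)$ injects into $\pi_1(\Omega)$. In particular, $\pi_1(\Omega)\ne1$, the manifold $Y_q$ is aspherical, and $\pi_1(Z_q)$ embeds in $\pi_1(Y_q)$.
\end{prop}
\begin{proof}
Call a face of $wD$ \emph{descending} if its wall separates $w\cP$ from $\cP$. Crossing a descending face lowers $|w|$ by one, and crossing any other face raises it by one. The half-spaces beyond two descending faces both contain $\cP$, so the two faces are adjacent. Thus for $w\ne1$ the union $A_w$ of the descending faces is one face or two adjacent faces. In the second case the odd face is an annulus, and $A_w$ deformation retracts onto the even face.

Suppose that $x\in wD\cap w'D$, where $w'\ne w$ and $|w'|\le|w|$. By the local picture of the tiling, every wall that separates the two tiles belongs to a face of $wD$ containing $x$. One of these faces must be descending. So $x\in A_w$.

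A compact subset of $\Omega$ lies in finitely many tiles. Enlarge this finite collection so that it is closed under crossing descending faces, and order it by $|w|$. The first tile is $D$. Each later tile $wD$ meets the union of the earlier ones exactly in $A_w$. By Lemma \ref{tile}, the face onto which $A_w$ retracts is $\pi_1$-injective in $wD$ and in the earlier tile across it. By induction and the gluing lemma, each partial union is aspherical, and all its tiles are $\pi_1$-injective in it. This proves the first assertion.

The faces have nontrivial fundamental groups, so $\pi_1(\Omega)\ne1$. The map $D/\langle g\rangle\to Y_q$ is $\pi_1$-injective, because the maps $\pi_1(D)\to\pi_1(\Omega)$ and $\langle g\rangle\to\G_q$ are injective. Now apply Lemma \ref{tile}.
\end{proof}

\begin{prop}\label{infinite}
For fixed $M$, the manifolds $\HH^4/\G_q$, $q\ge3$, represent infinitely many homeomorphism types.
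\end{prop}
\begin{proof}
The manifold $\HH^4/\G_q$ is the interior of a compact manifold with connected boundary $Y_q$. So $\pi_1(Y_q)$ is its fundamental group at infinity, and is a topological invariant. By Proposition \ref{wild}, it suffices to show that the fundamental group of a given closed orientable aspherical $3$-manifold $Y$ contains $\Pi_q=\pi_1(Z_q)$ for only finitely many $q\ge3$.

The group $\Pi_q$ is nonabelian and has nontrivial center. By the theorem of Jaco--Shalen and Johannson \cite[Theorem 2.5.1]{AFW}, a nonabelian centralizer of a nontrivial element of $\pi_1(Y)$ is conjugate into $\pi_1(S)$, for one of the finitely many Seifert pieces $S$ of $Y$. So we may assume that $\Pi_q<\pi_1(S)$.

Let $\psi:\pi_1(S)\to O$ be the projection to the group of the base orbifold. Its kernel is cyclic. Since $\Z_q*\Z_q$ has no nontrivial cyclic normal subgroup, $\Pi_q\cap\ker\psi$ lies in the center of $\Pi_q$. So $\psi(\Pi_q)$ surjects onto $\Z_q*\Z_q$ and is not virtually abelian. Hence $O$ is a discrete group of isometries of $\HH^2$, and $\psi(\Pi_q)$ is non-elementary. Its center is therefore trivial, and $\psi(\Pi_q)\cong\Z_q*\Z_q$. The orders of the torsion elements of $O$ are bounded, so $q$ is bounded.
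\end{proof}

\section{Dimension of Necklace Groups}\label{dimension}

\begin{prop}\label{dim}
There is an absolute constant $C_0$ such that $\delta_{\widehat\G}\le1+C_0/M$ for all $M$ and $q$.
\end{prop}
\begin{proof}
The map $s_v$ carries the part of $K$ outside $B_{\bar v}$ to the part of $K$ inside $B_v$, apart from a small piece near the center. We show that the total length of the images of $K$ therefore grows by a factor of at most $1+O(1/M)$ in each generation.

{\bf Step 1:} \emph{Coding.} Put $X_v=\inte B_v$ if $v$ is even, and $X_v=\inte B_v\setminus\bigcup_{u\sim v}\inte B_u$ if $v$ is odd. These sets partition $\bigcup_v\inte B_v$. Let $I_v=K\cap X_v$. An odd ball has a small neighbor, and $I_v$ contains the segment from $c_v$ to that neighbor, of length $(\sqrt2-1)r_v$. Hence
\begin{equation}\label{arc}
\cH^1(I_v)\ge r_v/3\qquad\text{for all }v.
\end{equation}
Write $v\to u$ if $u\ne\bar v$ and, in case $v$ is odd, also $u\not\sim v$. A word $v_1\dots v_m$ is \emph{admissible} if $v_i\to v_{i+1}$ for all $i<m$. If $s_v^{-1}X_v$ meets $X_u$, then $v\to u$.

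Fix $z\in\inte D$. If $w\in W\setminus\{1\}$, then $wz$ lies in a unique $X_{v_1}$. The wall $P_{v_1}$ separates $\cP$ from $w\cP$, and it is the only wall separating $\cP$ from $s_{v_1}\cP$. So $|s_{v_1}^{-1}w|=|w|-1$. Repeating this, we write
\begin{equation}\label{coding}
w=s_{v_1}\cdots s_{v_m},\qquad v_1\dots v_m\text{ admissible},\qquad m=|w|.
\end{equation}

{\bf Step 2:} \emph{For every admissible word, the ball $s_{v_1}\cdots s_{v_{m-1}}B_{v_m}$ lies in one of the $B_v$.} We use induction on $m$, the case $m=1$ being trivial. If $v_m\not\sim\bar v_{m-1}$, then $s_{v_{m-1}}B_{v_m}\subset B_{v_{m-1}}$, and we are done. Otherwise $v_{m-1}$ is even, and $s_{v_{m-1}}B_{v_m}=B_u$ for an odd $u\sim v_{m-1}$. It suffices to check that $v_1\dots v_{m-2}u$ is admissible, and we may assume $m\ge3$. If $v_{m-2}$ is even, then $u\ne\bar v_{m-2}$ by parity. If $v_{m-2}$ is odd, then $u\not\sim v_{m-2}$ by parity, and $u\ne v_{m-2}$ because $v_{m-1}\not\sim v_{m-2}$.

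{\bf Step 3:} \emph{Growth of length.} Let $\iota$ be an inversion centered at $z$, and define
\[
S_m=\sum_{v_1\dots v_m\text{ admissible}}\cH^1(\iota s_{v_1}\cdots s_{v_{m-1}}I_{v_m}).
\]
By (\ref{tail}), $S_1=\cH^1(\iota K)$ is finite. Put $N_v=s_v\bigl(K\setminus B(c_{\bar v},Mr_v)\bigr)$. Since $|s_v'(x)|=r_v^2|x-c_{\bar v}|^{-2}$, Lemma \ref{balls}(3) gives
\begin{equation}\label{tangle}
N_v\subset B(c_v,r_v/2),\qquad\cH^1(N_v)\le420\,r_v/M.
\end{equation}
We claim that, up to a finite set,
\begin{equation}\label{inclusion}
s_v\Bigl(\bigcup_{v\to u}I_u\Bigr)\subset I_v\cup N_v.
\end{equation}
The sets $I_u$ with $v\to u$ miss $\inte B_{\bar v}$. The translation from $B_{\bar v}$ to $B_v$ matches the radii in Lemma \ref{balls}(2), and the inversion preserves rays from $c_v$. So $s_v$ maps each $x\in K$ with $r_v<|x-c_{\bar v}|<Mr_v$ into $K\cap\inte B_v$. If $v$ is odd, the sets $I_u$ also miss the interiors of the two neighbors of $B_v$, which $s_v$ preserves. This proves (\ref{inclusion}).

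Fix an admissible word, and write $v=v_m$ and $\Psi=\iota s_{v_1}\cdots s_{v_{m-1}}$. The pole $p=\Psi^{-1}(\infty)$ lies in $Wz\subset\R^3$, and $|\Psi'(x)|$ is a constant multiple of $|x-p|^{-2}$. Since $z$ lies in none of the balls, Step 2 shows that $p\notin B_v$. For $x\in B_v$ and $y\in B(c_v,r_v/2)$ we therefore have
\[
|x-p|\le2|c_v-p|\le4|y-p|,\qquad\text{so}\qquad|\Psi'(y)|\le16|\Psi'(x)|.
\]
With (\ref{arc}) and (\ref{tangle}), this gives $\cH^1(\Psi N_v)\le(C_1/M)\cH^1(\Psi I_v)$, where $C_1=16\cdot3\cdot420$. The $I_u$ are disjoint, so summing (\ref{inclusion}) over all admissible words yields
\[
S_{m+1}\le(1+C_1/M)S_m.
\]

{\bf Step 4:} \emph{The Poincar\'e series.} Let $\g=wg^j\in\widehat\G$, with $w$ written as in (\ref{coding}). Choose a ball $u$ of $K_0$ such that $v_1\dots v_m(g^ju)$ is admissible. This word determines $\g$, and its term in $S_{m+1}$ is $\cH^1(\iota\g I_u)$. In the metric $\angle_o$, the derivative of $\g$ is everywhere at least $e^{-\dis(o,\g o)}$. So this term is at least $c\,e^{-\dis(o,\g o)}$, with $c>0$ independent of $\g$. By (\ref{wordlength}), for $t>0$ we get
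\[
\sum_{\g\in\widehat\G}e^{-(1+t)\dis(o,\g o)}\le\frac{S_1}c\sum_{m\ge0}e^{-t\alpha(m-2)/2}(1+C_1/M)^m.
\]
The right side converges when $t>2C_1/(\alpha M)$. Thus $C_0=2C_1/\alpha$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Fix $M\ge10$ with $C_0/M<\varepsilon$. By Lemma \ref{tiling} and Proposition \ref{free}, the groups $\G_q<\Isom^+(\HH^4)$ are convex cocompact and free of one rank $r$. They satisfy (i) by Proposition \ref{dim} and (A). They satisfy (ii) by Proposition \ref{wild}, because the complement of a tame Cantor set in $\Sp^3$, such as a classical Schottky limit set, is simply connected. By Proposition \ref{infinite}, a subsequence satisfies (iii).
\end{proof}

\end{document}
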